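\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{setup}[equation]{Setup}
\theoremstyle{remark}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\mathbf{R}\underline{\operatorname{Hom}}}
\newcommand{\Lot}{\otimes^{\mathbf{L}}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}_{\mathrm{gr}}}
\newcommand{\Dsg}{\mathrm{D}^{\mathrm{sg}}_{\mathrm{gr}}}
\newcommand{\Dqgr}{\mathrm{D}_{\mathrm{qgr}}}
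\newcommand{\Perf}{\mathrm{Perf}_{\mathrm{gr}}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}
\title{Gorenstein dg-algebras without the Artin-Schelter condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a connected graded algebra over any field has a rational Hilbert series whenever its residue field has finite Gorenstein dimension. The same holds for dg-algebras with bounded cohomology. Neither Noetherianity nor the Artin-Schelter condition is assumed. It follows that every Noetherian connected graded algebra with a dualizing complex, balanced or not, has finite integral Gelfand-Kirillov dimension. As an application, we attach a Gorenstein parameter to every Iwanaga-Gorenstein dg-algebra and prove Orlov's Theorem for such algebras on the level of localizing invariants.
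\end{abstract}

\maketitle

\section{Introduction}

Let $\kk$ be a field and $R$ a finitely generated, commutative, connected graded $\kk$-algebra. By the Hilbert-Serre Theorem, the series $h_R(t)=\sum_i \dim_\kk(R_i)\,t^i$ is a rational function. If $R$ is Gorenstein, then $h_R(t^{-1})=\pm t^a h_R(t)$ for an integer $a$, the Gorenstein parameter of $R$ \cite{Sta}. Orlov discovered that this integer measures the difference between the graded singularity category $\Dsg(R)$ and the derived category $\Dqgr(R)$ of the associated projective scheme. His theorem also holds for noncommutative algebras, and Brown-Sridhar extended it to dg-algebras.

Let us recall the hypotheses. Let $A$ be a Noetherian connected dg-algebra (Setup~\ref{setup:noeth}), and write $D$ for both $\RHom_A(-,A)$ and $\RHom_{A^\op}(-,A)$. In \cite[Definition 2.18]{BS}, $A$ is called Gorenstein if:
\begin{enumerate}
\item[(G1)] $D$ sends $\Db(A)$ to $\Db(A^\op)$, and vice versa;
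\item[(G2)] the biduality map $M\to DDM$ is an isomorphism on both of these categories;
\item[(G3)] $D\kk\cong\kk(a)[n]$ for some $a,n\in\Z$.
\end{enumerate}
Condition (G3) is the \emph{Artin-Schelter condition}. We call $A$ \emph{Iwanaga-Gorenstein} if it satisfies (G1) and (G2). This is the Gorenstein condition of Frankild-J\o rgensen \cite{FJ}, and it holds for every Noetherian connected graded algebra of finite self-injective dimension on both sides.

\begin{thm}[\cite{Orl}, {\cite[Theorem 1.3]{BS}}]\label{thm:orlov}
Suppose $A$ satisfies \textup{(G1)--(G3)}, and $A^0$ is commutative or Gorenstein. If $a\ge0$, then $\Dqgr(A)$ has a semiorthogonal decomposition into $a$ exceptional objects and $\Dsg(A)$. If $a\le0$, then $\Dsg(A)$ has a semiorthogonal decomposition into $-a$ exceptional objects and $\Dqgr(A)$.
\end{thm}

Brown-Sridhar leave open whether (G3) follows from (G1) and (G2) \cite[Remark 2.19(2)]{BS}. An algebra constructed by Rogalski-Sierra shows that it does not (Example~\ref{ex:RS}). What, then, remains of Orlov's Theorem without (G3)?

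The first difficulty is to define $a$. The commutative case suggests reading it off from the Hilbert series, but the usual proof of rationality divides by central elements, and a noncommutative algebra may have none. It is a longstanding question whether Noetherian connected graded algebras have rational Hilbert series, or even polynomial growth. Stephenson-Zhang \cite{SZ} proved that their growth is subexponential, and that it is polynomial when the global dimension is finite. The other published approaches we know of use a supply of normal elements; see \cite{JZ}, which treats Stanley's functional equation under hypotheses of this kind.

Our main result is that duality alone forces rationality. Call a dg-module $M$ \emph{reflexive} if $M$ and $DM$ have degreewise finite free resolutions and $M\to DDM$ is an isomorphism (Definition~\ref{def:reflexive}). For ordinary modules, this is finiteness of Gorenstein dimension in the sense of Auslander-Bridger \cite{AB}. Hilbert series of dg-modules are defined using Euler characteristics (Notation~\ref{notation}).

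\begin{thm}\label{main}
Let $\kk$ be any field and $A$ a connected dg-algebra with bounded cohomology, not necessarily Noetherian. Assume $\kk$ is reflexive.
\begin{enumerate}
\item There is a nonzero $g\in\Z[t]$ such that $g\,h_M\in\Z[t^{\pm1}]$ for every reflexive dg-module $M$. In particular, $h_A$ is rational.
\item For every such $M$, the series $h_{DM}$ is rational, and
$$
\frac{h_{DM}(t)}{h_A(t)}=\frac{h_M(t^{-1})}{h_A(t^{-1})}.
$$
\end{enumerate}
\end{thm}

For instance, every Koszul algebra satisfying (G3) on both sides has a rational Hilbert series (Example~\ref{ex:AS}). This is the Gorenstein case of the rationality problem of Polishchuk-Positselski \cite[Chapter 7]{PP}. In the Noetherian setting, Theorem~\ref{main} shows that (G3) always holds numerically:

\begin{cor}\label{cor:param}
Let $A$ be an Iwanaga-Gorenstein dg-algebra.
\begin{enumerate}
\item There are $N,d\ge1$ such that $(1-t^N)^d\,h_M\in\Z[t^{\pm1}]$ for all $M\in\Db(A)$.
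\item There are $a\in\Z$ and $\epsilon=\pm1$ such that $h_{D\kk}=\epsilon t^{-a}$ and $h_A(t^{-1})=\epsilon t^a h_A(t)$.
\end{enumerate}
\end{cor}

We call $a$ the \emph{Gorenstein parameter} of $A$. When (G3) holds, it is the usual one. Allowing dg-algebras also has a consequence for ordinary algebras that are not Gorenstein in any sense.

\begin{cor}\label{cor:GK}
Let $B$ be a Noetherian connected graded algebra with a graded dualizing complex. The Hilbert function of every finitely generated graded $B$-module is eventually quasi-polynomial, and its Gelfand-Kirillov dimension is a nonnegative integer. Moreover, $\operatorname{Kdim}B\le\operatorname{GKdim}B<\infty$.
\end{cor}

The dualizing complex need not be balanced. Balanced dualizing complexes, the usual tool of noncommutative projective geometry, exist only under Artin-Zhang's condition $\chi$ \cite{AZ,VdB}; see \cite{BSS} for dg-algebras. None of our arguments use $\chi$.

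We can now answer the question above. By a \emph{localizing invariant} we mean a functor from small dg-categories to spectra that inverts Morita equivalences, sends exact sequences to cofiber sequences, and preserves filtered colimits. Nonconnective $K$-theory, Hochschild homology, and topological $K$-theory are examples.

\begin{thm}\label{thm:invariants}
Let $A$ be an Iwanaga-Gorenstein dg-algebra with Gorenstein parameter $a$, and let $E$ be a localizing invariant.
\begin{enumerate}
\item If $a\ge0$, then $E(\Dqgr(A))\simeq E(\Dsg(A))\oplus E(\kk)^{\oplus a}$.
\item If $a\le0$, then $E(\Dsg(A))\simeq E(\Dqgr(A))\oplus E(\kk)^{\oplus(-a)}$.
\end{enumerate}
These equivalences are induced by dg-functors that do not depend on $E$.
\end{thm}

In particular, over $\mathbb C$, the Lattice Conjecture holds for $\Dsg(A)$ if and only if it holds for $\Dqgr(A)$ (Corollary~\ref{cor:lattice}). We do not settle the Lattice Conjecture itself, nor the rationality question for Noetherian algebras without a dualizing complex.

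Here is the idea behind Theorem~\ref{main}. Consider the twists of $\kk$ inside the singularity category. The Hochschild complex of the category they form is built from free modules over $\kk[z]$, where $z$ is the grading twist. Biduality for $\kk$ says that this complex becomes exact modulo $z$, and so its homology is finite dimensional in each degree. This step is modeled on Milnor's argument for infinite cyclic coverings \cite{Mil}. The twists of $\kk$ are then numerically dependent, which gives a linear recurrence. In characteristic $p$, Hochschild traces only see dimensions modulo $p$, and we use the cyclotomic Frobenius to recover them exactly.

The paper is organized as follows. Section~\ref{sec:background} contains background and examples. Section~\ref{sec:HH} proves the finiteness results just described. We deduce Theorem~\ref{main} and its corollaries in Section~\ref{sec:proof}, and we prove Theorem~\ref{thm:invariants} in Section~\ref{sec:orlov}.

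\begin{notation}\label{notation}
We follow the indexing of \cite{BS}. In a bigraded space $V=\bigoplus V_i^j$, the subscript is the internal degree and the superscript is the cohomological degree. We set $V(m)_i=V_{i+m}$ and $V[m]^j=V^{j+m}$, and $V^*$ denotes the bigraded dual. If $V$ is a complex and each $H(V)_i$ is finite dimensional, its \emph{Hilbert series} is
$$
h_V(t)=\sum_{i,j}(-1)^j\dim_\kk H^j(V)_i\;t^i.
$$
Modules are right modules unless we say otherwise. Triangulated categories carry their standard dg-enhancements.
\end{notation}

\section{Resolutions and duality over dg-algebras}\label{sec:background}

A \emph{dg-algebra} is a bigraded $\kk$-algebra $A$ with a differential of internal degree $0$ and cohomological degree $1$ satisfying the Leibniz rule. It is \emph{connected} if $A_0=\kk$, and $A_i^j=0$ whenever $i<0$ or $j>0$. All dg-algebras below are connected.

Let $M$ be a dg-module with $H(M)_i=0$ for $i\ll0$. Adjoining free generators one internal degree at a time, so as to kill the cohomology of the mapping cone in that degree, gives a semi-free resolution $V\otimes_\kk A\to M$ with $\partial(V_i)\subseteq V_{<i}\otimes A$. We call it the \emph{minimal resolution} of $M$. Notice that $V\cong H(M\Lot_A\kk)$.

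\begin{dfn}\label{def:reflexive}
A dg-module $M$ is \emph{pseudo-coherent} if $H(M)_i=0$ for $i\ll0$, and the space $V=H(M\Lot_A\kk)$ has the following properties: each $V_i$ and each $V^j$ is finite dimensional, and $V^j=0$ for $j\gg0$. In this case we set $\beta_M=h_V\in\Z(\!(t)\!)$. The same terminology applies to left modules. We say $M$ is \emph{reflexive} if $M$ and $DM$ are pseudo-coherent and $M\to DDM$ is an isomorphism.
\end{dfn}

The reflexive dg-modules form a thick subcategory $\cG$ of the derived category. It is stable under twists, and it contains the thick subcategory $\Perf(A)$ generated by the $A(i)$.

\begin{lemma}\label{lem:euler}
If $\kk$ is pseudo-coherent, then each $H(A)_i$ is finite dimensional, and $h_M=\beta_Mh_A$ for every pseudo-coherent left or right dg-module $M$. In particular, $\beta_\kk=1/h_A$.
\end{lemma}

\begin{proof}
In internal degree $i$, a minimal resolution has a finite filtration with quotients $V_n\otimes A_{i-n}$. For $M=\kk$ we have $V_0=\kk$ and $V_{<0}=0$, so the first claim follows by induction on $i$. The second follows by taking Euler characteristics.
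\end{proof}

Filtering by internal degree also shows that the dg-modules with finite dimensional total cohomology form the thick subcategory generated by the $\kk(i)$. We denote this subcategory by $\cS$.

We will work under two sets of hypotheses. The first is that of Theorem~\ref{main}.

\begin{setup}\label{setup}
Let $A$ be a connected dg-algebra such that $H^j(A)=0$ for $j\ll0$ and $\kk$ is reflexive.
\end{setup}

\begin{setup}\label{setup:noeth}
Let $A$ be a connected dg-algebra such that $H^0(A)$ is Noetherian on both sides and $H(A)$ is finitely generated over $H^0(A)$ on both sides. Let $\Db(A)$ be the derived category of dg-modules with finitely generated total cohomology. Set $\Dsg(A)=\Db(A)/\Perf(A)$ and $\Dqgr(A)=\Db(A)/\cS$.
\end{setup}

In Setup~\ref{setup:noeth}, every $M\in\Db(A)$ is pseudo-coherent. Indeed, repeatedly killing the top cohomology with a finitely generated free module produces a bounded above semi-free resolution with finitely many generators in each cohomological degree. Finiteness in each internal degree follows from the bar construction. Thus an Iwanaga-Gorenstein dg-algebra and its opposite both satisfy Setup~\ref{setup}, and every object of $\Db(A)$ is reflexive.

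\subsection{Examples}

Recall that an ordinary connected graded algebra is \emph{Ext-finite} if $\kk$ has a resolution by finitely generated free modules. Koszul algebras with finitely many generators are Ext-finite.

\begin{example}\label{ex:AS}
Suppose $A$ is Ext-finite and satisfies (G3) on both sides. We check that $\kk$ is reflexive. The biduality map has the form $\eta\colon\kk\to\kk(b)[m]$. The map $D\eta\colon (D\kk)(-b)[-m]\to D\kk$ is a split surjection, since the biduality map of $D\kk$ is a section. Both sides have one-dimensional cohomology, so $b=m=0$ and $\eta\ne0$. Hence $\eta$ is an isomorphism.
\end{example}

\begin{example}\label{ex:RS}
Rogalski-Sierra \cite{RS} construct Noetherian Koszul algebras of global dimension $4$, with Hilbert series $(1-t)^{-4}$, that fail the Artin-Schelter condition. Every object of $\Db(A)$ or $\Db(A^\op)$ is perfect, so (G1) and (G2) hold. These algebras therefore answer the question in \cite[Remark 2.19(2)]{BS} negatively. Tensoring with $\kk[x]/(x^2)$ gives examples of infinite global dimension.
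\end{example}

Let $B$ be a Noetherian connected graded algebra. A \emph{graded dualizing complex} is a bounded complex $R$ of graded $B$-bimodules such that, on each side, $R$ has finitely generated cohomology and finite injective dimension, and the homothety map from $B$ to the derived endomorphisms of $R$ is an isomorphism. In this case $\RHom_B(-,R)$ and $\RHom_{B^\op}(-,R)$ are inverse dualities between $\Db(B)$ and $\Db(B^\op)$ \cite[Section 3]{Yek}. The following construction is due to J\o rgensen in the commutative case \cite{Jor}.

\begin{prop}\label{prop:trivial}
If $B$ has a graded dualizing complex, then $B=H^0(A)$ for an Iwanaga-Gorenstein dg-algebra $A$.
\end{prop}

\begin{proof}
After twisting, shifting, and truncating, we may assume that $R$ lies in positive internal degrees and negative cohomological degrees. Let $A=B\oplus R$ be the square-zero extension. It satisfies Setup~\ref{setup:noeth}, and $H^0(A)=B$.

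Let $\rho\colon A\to R$ be the projection. The map $A\to\RHom_B(A,R)$ given by $x\mapsto\rho(x\cdot-)$ is the direct sum of the identity of $R$ and the homothety map, so it is an isomorphism. By adjunction, composing with $\rho$ gives an isomorphism $DM\cong\RHom_B(M,R)$ over $B^\op$ for every dg-$A$-module $M$. The same holds for left modules, and (G1) follows. These isomorphisms identify $M\to DDM$ with the biduality map for $R$, which gives (G2).
\end{proof}

\begin{remark}
Ext-finiteness alone does not imply rationality. In characteristic $0$, the enveloping algebra of the positive part of the Witt algebra is Ext-finite \cite{Gon}, and its Hilbert series is $\prod_{n\ge1}(1-t^n)^{-1}$.
\end{remark}

\section{Hochschild homology in the singularity category}\label{sec:HH}

Throughout this section, $A$ is as in Setup~\ref{setup}, so that $\cS\subseteq\cG$. We model $\cG$ by a small dg-category of semi-free modules that is closed under twists. Let $\cU=\cG/\Perf(A)$ be the dg-quotient \cite{Dri}. The twist acts on $\cG$ and $\cU$ by strict automorphisms.

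The morphism complex $\cU(M,N)$ is the cone of the composition map
$$
\cG(M,-)\Lot_{\Perf(A)}\cG(-,N)\to\cG(M,N).
$$
Since the $A(i)$ generate $\Perf(A)$, this gives a natural exact triangle
\begin{equation}\label{eq:tate}
(N\Lot_ADM)_0\to\RHom_A(M,N)_0\to\cU(M,N).
\end{equation}
Fix a semi-free resolution of $\kk$, and let $e_i$ be its twist representing $\kk(-i)$. For $N=e_i$, the first term of \eqref{eq:tate} is $(\kk\Lot_ADM)_{-i}$, and the second is dual to $(M\Lot_A\kk)_i$. Hence $\cU(M,e_i)$ has finite dimensional total cohomology. Writing $\langle M,e_i\rangle$ for its Euler characteristic, we have an equality of two-sided formal series
\begin{equation}\label{eq:series}
\sum_{i\in\Z}\langle M,e_i\rangle\,t^i=\beta_M(t)-\beta_{DM}(t^{-1}).
\end{equation}
Our goal is to find a linear recurrence for the coefficients of this series.

\subsection{The twists of the residue field}

The complex $\cG(e_i,e_j)$ is exact for $i>j$ and is quasi-isomorphic to $\kk$ for $i=j$. The full subcategory of $\cG$ on the $e_i$ is therefore quasi-equivalent to its subcategory $\cE$ given by
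$$
\cE(e_i,e_j)=\cG(e_i,e_j)\ \text{ for } i<j,\qquad \cE(e_i,e_i)=\kk,\qquad \cE(e_i,e_j)=0\ \text{ for } i>j.
$$
Let $\cF$ be the full subcategory of $\cU$ on the $e_i$. We have a dg-functor $\cE\to\cF$. Let $S_i$ (resp.\ $S^i$) be the contravariant (resp.\ covariant) $\cE$-module with value $\kk$ at $e_i$ and $0$ elsewhere. Since $\cE$ is directed, any module whose cohomology is supported at $e_i$ is quasi-isomorphic to a sum of shifts of $S_i$ (resp.\ $S^i$).

\begin{lemma}\label{lem:key}
For all $i,j\in\Z$, we have:
\begin{enumerate}
\item $S^j\Lot_\cE S_i\simeq(A_{i-j})^*$;
\item $\cF(e_j,-)\Lot_\cE S_i\simeq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By twisting, we may assume $i=0$. The right dg-module $A^*$ is the union of its submodules $Y_r=(A/A_{\ge r})^*$, which lie in $\cS$ by Lemma~\ref{lem:euler}. Let $N\in\cS$. The quotient $A^*/Y_r$ lies in internal degrees $\le-r$, so for $r\gg0$ we have
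$$
\RHom_A(N,Y_r)_0\simeq\RHom_A(N,A^*)_0\simeq(N_0)^*.
$$
Thus $S_0$ is the homotopy colimit of the $\cE$-modules represented by the $Y_r$. The inclusion $\cE\to\cS$ is a Morita equivalence. For any dg-functor $G$ from $\cS$ to complexes, we therefore have
$$
G\Lot_\cE S_0\simeq\operatorname{hocolim}_rG(Y_r).
$$
The functor $G(N)=N_j$ restricts to $S^j$, and this gives (1).

For (2), take $G=\cU(M,-)$ with $M=e_j$. By \eqref{eq:tate}, it suffices to show that
$$
A^*\Lot_ADM\to\RHom_A(M,A^*)\simeq M^*
$$
is an isomorphism. Up to sign, this map sends $\lambda\otimes f$ to $\lambda\circ f$. Its $\kk$-dual is a map $M^{**}\to\RHom_{A^\op}(DM,A^{**})$. Under the quasi-isomorphisms $M\simeq M^{**}$ and $A\simeq A^{**}$, this is the biduality map $M\to DDM$, which is an isomorphism because $\kk$ is reflexive.
\end{proof}

\begin{lemma}\label{lem:epi}
Composition induces a quasi-isomorphism $\cF\Lot_\cE\cF\to\cF$.
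\end{lemma}

\begin{proof}
Fix $l\in\Z$, and let $J$ be the fiber of the map of contravariant $\cE$-modules $\cE(-,e_l)\to\cF(-,e_l)$. By \eqref{eq:tate}, we have $J(e_i)\simeq(\kk\Lot_AD\kk)_{i-l}$, and this is exact for $i\ll0$. The values $J(e_i)$ with $i\le n$ form a submodule $J_{\le n}$, and $J$ is the union of these submodules. Each $J_{\le n}$ has cohomology at only finitely many objects. Hence $J$ lies in the localizing subcategory generated by the $S_i$.

By Lemma~\ref{lem:key}(2), $\cF(e_j,-)\Lot_\cE J$ is exact for all $j$. So the map $\cF(e_j,e_l)\to\cF(e_j,-)\Lot_\cE\cF(-,e_l)$ is a quasi-isomorphism. It is a section of composition, and the lemma follows.
\end{proof}

For a finite interval $I\subseteq\Z$, let $\cE_I\subseteq\cE$ be the full subcategory on the $e_i$ with $i\in I$. We index Hochschild homology homologically.

\begin{prop}\label{prop:HH}
Each $\HH_n(\cF)$ is finite dimensional. Moreover, there is an integer $n_0$ such that $\HH_n(\cE_I;\cF)=0$ for all $n<n_0$ and all finite intervals $I$.
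\end{prop}

\begin{proof}
By Lemma~\ref{lem:epi} and the trace property of Hochschild homology,
$$
\HH(\cF)\simeq\HH(\cF;\cF\Lot_\cE\cF)\simeq\HH(\cE;\cF).
$$
The right side is computed by the normalized Hochschild complex
$$
C=\bigoplus_{m\ge0}\ \bigoplus_{i_0<\dots<i_m}\cF(e_{i_m},e_{i_0})\otimes\cE(e_{i_{m-1}},e_{i_m})\otimes\cdots\otimes\cE(e_{i_0},e_{i_1})[m].
$$
Each face map deletes one index, so $C$ has an increasing filtration by the width $w=i_m-i_0$. On the associated graded complex, only the inner faces survive. By Lemma~\ref{lem:key}(1), the summand with endpoints $i-w$ and $i$ is quasi-isomorphic to
$$
Q_w=\cF(e_w,e_0)\otimes(A_w)^*.
$$
Each $Q_w$ has finite dimensional total homology. For $w>0$, the triangle \eqref{eq:tate} gives $\cF(e_w,e_0)\simeq(\kk\Lot_AD\kk)_w[1]$. As $D\kk$ is pseudo-coherent, the lowest homological degree in which this complex has homology tends to $\infty$ with $w$. The complexes $(A_w)^*$ have homology in a bounded range independent of $w$. Therefore:
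\begin{equation}\label{eq:conn}
\text{for each } n, \text{ we have } H_{\le n}(Q_w)=0 \text{ for all but finitely many } w.
\end{equation}
In particular, there is an $n_0$ such that $H_{<n_0}(Q_w)=0$ for all $w$. The subcomplex of $C$ with all indices in $I$ computes $\HH(\cE_I;\cF)$, so the second claim follows.

Let $z$ be the automorphism of $C$ that lowers every index by $1$. Let $C^-\subseteq C$ be the subcomplex given by $i_m\le0$. It is a complex of free $\kk[z]$-modules, and $C=C^-[z^{-1}]$. Its width filtration has quotients quasi-isomorphic to $\kk[z]\otimes Q_w$. By \eqref{eq:conn}, each $H_n(C^-)$ is a finitely generated $\kk[z]$-module.

The quotient $C^-/zC^-$ consists of the terms with $i_m=0$, with the face deleting $i_m$ replaced by zero. This is the normalized bar complex for $\cF(e_0,-)\Lot_\cE S_0$, which is exact by Lemma~\ref{lem:key}(2). Thus $z$ acts bijectively on $H_n(C^-)$. A finitely generated $\kk[z]$-module on which $z$ is surjective is finite dimensional. We conclude that $H_n(C)=H_n(C^-)$ is finite dimensional.
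\end{proof}

\subsection{Numerical dependence}

For $i\in\Z$, let $y_i\in\Z^{\operatorname{Ob}\cG}$ be the function $M\mapsto\langle M,e_i\rangle$.

\begin{prop}\label{prop:rank}
The functions $y_i$ span an abelian group of finite rank.
\end{prop}

In characteristic $0$, this is the standard trace argument. For smooth and proper dg-categories in characteristic $p$, Tabuada bounded numerical Grothendieck groups using topological periodic cyclic homology \cite{Tab}. The category $\cF$ need not be smooth, so we argue with the Frobenius instead.

We first recall the facts we need; see \cite{NS}, \cite[Section 6]{BMS}, and \cite{AMN}. Let $\kk$ be perfect of characteristic $p$. Let $W$ be its ring of Witt vectors, $F$ the Frobenius of $W$, and $\TT$ the circle group. Let $\mathcal C$ be a small dg-category, and set $X=\THH(\mathcal C)$.
\begin{enumerate}
\item[(T1)] We have $\pi_*\THH(\kk)=\kk[u]$ with $u$ in degree $2$. The spectrum $X$ is a $\THH(\kk)$-module, and $X/u\simeq\HH(\mathcal C)$. The same holds with coefficients in a dg-bimodule.
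\item[(T2)] We have $\pi_*\THH(\kk)^{h\TT}=W[u,v]/(uv-p)$ with $v$ in degree $-2$, and $X^{h\TT}/v\simeq X$.
\item[(T3)] Suppose $X$ is bounded below. There are maps $\mathrm{can},\varphi\colon X^{h\TT}\to X^{t\TT}$, natural in $\mathcal C$ and semilinear over the corresponding ring maps for $\kk$. The fiber of $\mathrm{can}$ is $\Sigma X_{h\TT}$.
\item[(T4)] For $\mathcal C=\kk$, the map $\mathrm{can}$ identifies $\pi_0X^{t\TT}$ with $W$, the map $\varphi$ induces $F$ on $\pi_0$, and $\varphi(v)$ is divisible by $p$.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:rank}]
Each $M\in\cG$ gives a dg-functor $\cU(M,-)$ from $\cF$ to perfect complexes of vector spaces. Suppose first that $\operatorname{char}\kk=0$. These functors induce a $\kk$-linear map $\HH_0(\cF)\to\kk^{\operatorname{Ob}\cG}$ that sends the class of $e_i$ to $y_i$. Integer vectors that are independent over $\Z$ remain independent over $\kk$. The rank is therefore at most $\dim_\kk\HH_0(\cF)$, which is finite by Proposition~\ref{prop:HH}.

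Now suppose $\operatorname{char}\kk=p$. Extending scalars in $\cE$, $\cF$, and the functors $\cU(M,-)$ preserves the $y_i$ and the conclusions of Lemma~\ref{lem:epi} and Proposition~\ref{prop:HH}. We may thus assume $\kk$ is perfect. Set $X=\THH(\cF)$.

\smallskip
\emph{Step 1: $X$ is bounded below, and each $\pi_nX$ is finite dimensional over $\kk$.}
By Lemma~\ref{lem:epi} and the trace property of $\THH$ \cite[Section 6]{BM}, we have
$$
X\simeq\THH(\cE;\cF)\simeq\operatorname{colim}_I\THH(\cE_I;\cF).
$$
The category $\cE_I$ is finite, directed, and proper. The restriction of $\cF$ to $\cE_I$ has finite dimensional cohomology, so it lies in the thick subcategory generated by the representable dg-bimodules. The functor $\THH(\cE_I;-)$ sends a representable dg-bimodule to a module of the form $\THH(\kk)\otimes_\kk\cE(e_i,e_j)$. Hence $\THH(\cE_I;\cF)$ is bounded below.

By (T1), its lowest nonzero homotopy group is a homology group of $\HH(\cE_I;\cF)$, and so lies in degree at least $n_0$. Passing to the colimit, we get $\pi_nX=0$ for $n<n_0$. The exact sequences $\pi_{n-2}X\to\pi_nX\to\HH_n(\cF)$ now give finite dimensionality by induction on $n$.

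\smallskip
\emph{Step 2: Frobenius is divisible by $p$ on a submodule of finite colength.}
The functors $\cU(M,-)$ induce $W$-linear maps
$$
\tau\colon\pi_0X^{h\TT}\to W^{\operatorname{Ob}\cG}\quad\text{and}\quad\tau'\colon\pi_0X^{t\TT}\to W^{\operatorname{Ob}\cG}.
$$
By (T3) and (T4), we have $\tau'\circ\mathrm{can}=\tau$ and $\tau'\circ\varphi=F\circ\tau$, where $F$ acts coordinatewise. Let $\Lambda$ be the image of $\tau$. The class of a perfect complex of vector spaces in $\pi_0\THH(\kk)^{h\TT}=W$ is its Euler characteristic, by additivity. So $\tau$ sends the class of $e_i$ to $y_i$, and $y_i\in\Lambda$.

The cokernel of $\mathrm{can}$ on $\pi_0$ embeds in $\pi_{-2}X_{h\TT}$. Since $X$ is bounded below, the homotopy orbit spectral sequence shows that this group is killed by some power $p^c$. Thus $p^c\operatorname{im}(\tau')\subseteq\Lambda$. Define
$$
\Lambda_1=\tau\bigl(v^{c+1}\cdot\pi_{2c+2}X^{h\TT}\bigr)\subseteq\Lambda.
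$$
Since $p$ divides $\varphi(v)$, we have
\begin{equation}\label{eq:frob}
F(\Lambda_1)\subseteq p^{c+1}\operatorname{im}(\tau')\subseteq p\Lambda.
\end{equation}
The module $\Lambda/\Lambda_1$ is a subquotient of $\pi_0(X^{h\TT}/v^{c+1})$. By (T2), $X^{h\TT}/v^{c+1}$ is an iterated extension of $c+1$ shifts of $X$. By Step 1, $\Lambda/\Lambda_1$ therefore has finite length over $W$; call this length $\ell$.

\smallskip
\emph{Step 3: the rank is at most $\ell$.}
Suppose $m$ of the $y_i$ are independent over $\Z$. Some $m\times m$ minor of these vectors is nonzero, so they form a basis of a $W[1/p]$-subspace $U\subseteq W[1/p]^{\operatorname{Ob}\cG}$. Set $L=\Lambda\cap U$ and $L_1=\Lambda_1\cap U$. The module $L$ contains our basis, and it embeds in $W^m$ via the coordinates of the minor. Hence $L$ is a lattice in $U$, and $L_1$ is a sublattice of colength at most $\ell$.

For a lattice $L'\subseteq U$, let $\nu(L')$ be the valuation of the determinant of a basis of $L'$, written in our basis of $U$. The map $F$ is a semilinear bijection of $U$ that fixes our basis, so $\nu(FL')=\nu(L')$. By \eqref{eq:frob}, we have $FL_1\subseteq p\Lambda\cap U=pL$. Therefore
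$$
\nu(L)+m=\nu(pL)\le\nu(FL_1)=\nu(L_1)\le\nu(L)+\ell,
$$
and $m\le\ell$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{prop:rank}, there are integers $c_0,\dots,c_r$, not all zero, such that $\sum_ic_i\langle M,e_i\rangle=0$ for every reflexive $M$. Applying this to $M(n)$ gives $\sum_ic_i\langle M,e_{i+n}\rangle=0$ for all $n\in\Z$. In other words, $f=\sum_ic_it^{-i}$ annihilates the series \eqref{eq:series}, so that
$$
f(t)\,\beta_M(t)=f(t)\,\beta_{DM}(t^{-1}).
$$
The exponents on the left are bounded below, and those on the right are bounded above. Both sides are therefore equal to the same Laurent polynomial. It follows that $\beta_M$ and $\beta_{DM}$ are rational, and that $\beta_{DM}(t)=\beta_M(t^{-1})$ as rational functions.

Taking $M=\kk$ and using Lemma~\ref{lem:euler}, we see that $g=f/h_A$ is a nonzero Laurent polynomial with integer coefficients. For any reflexive $M$, we then have $g\,h_M=f\beta_M\in\Z[t^{\pm1}]$. Multiplying $g$ by a power of $t$ proves (1). By Lemma~\ref{lem:euler}, the equality $\beta_{DM}(t)=\beta_M(t^{-1})$ is (2).
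\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:param}]
By \cite{SZ}, a Noetherian connected graded algebra has subexponential growth. Applying this to $H^0(A)$, we see that $h_M$ converges for $0<|t|<1$ for every $M\in\Db(A)$. By Theorem~\ref{main}, $h_M$ is rational. By Fatou's lemma on rational series with integer coefficients, we may write it in lowest terms as a Laurent polynomial divided by some $q\in\Z[t]$ with $q(0)=1$. The inverses of the roots of $q$ are algebraic integers, all of whose conjugates have absolute value at most $1$. By Kronecker's theorem, they are roots of unity. Since $q$ divides the polynomial $g$ of Theorem~\ref{main}, which is independent of $M$, this proves (1).

For (2), set $r=h_{D\kk}$. Theorem~\ref{main}(2) gives $r(t)=h_A(t)/h_A(t^{-1})$, so $r(t)r(t^{-1})=1$. Thus $\operatorname{ord}_\zeta r=-\operatorname{ord}_{1/\zeta}r$ for all $\zeta\in\mathbb C^\times$. By (1), applied to $A^\op$, every pole of $r$ in $\mathbb C^\times$ is a root of unity, and hence so is every zero. If $\zeta$ is a root of unity, then $1/\zeta=\bar\zeta$, and so $\operatorname{ord}_\zeta r=\operatorname{ord}_{1/\zeta}r$ because $r$ has rational coefficients. We conclude that $r$ has no zeros or poles in $\mathbb C^\times$. So $r=\epsilon t^{-a}$ for some $a\in\Z$ and some constant $\epsilon$, and $\epsilon^2=1$.
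\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:GK}]
Choose $A$ as in Proposition~\ref{prop:trivial}. Every finitely generated graded $B$-module $M$ is an object of $\Db(A)$. By Corollary~\ref{cor:param}(1), there are $N$ and $d$, independent of $M$, such that $(1-t^N)^dh_M\in\Z[t^{\pm1}]$. The Hilbert function of $M$ is therefore eventually quasi-polynomial.

Suppose $M\ne0$, and let $\delta$ be the order of the pole of $h_M$ at $t=1$. Since the coefficients of $h_M$ are nonnegative, $\delta\ge0$ and no pole on the unit circle has larger order. It follows that
$$
\sum_{i\le n}\dim_\kk M_i\sim e(M)\,\frac{n^\delta}{\delta!},\qquad\text{where}\quad e(M)=\lim_{t\to1}(1-t)^\delta h_M(t)\in N^{-d}\,\Z_{>0}.
$$
Thus $\operatorname{GKdim}M=\delta$ \cite[Chapter 6]{KL}.

Hilbert series are additive, so a descending chain of graded submodules of $M$ has at most $N^de(M)$ factors of Gelfand-Kirillov dimension $\delta$. By induction on $\delta$, the graded Krull dimension of $M$ is at most $\delta$. Finally, sending a right ideal of $B$ to its ideal of highest-degree terms preserves strict inclusions. So $\operatorname{Kdim}B$ is at most the graded Krull dimension of $B$.
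\end{proof}

\section{Application to Orlov's Theorem and the Lattice Conjecture}\label{sec:orlov}

Let $A$ be Iwanaga-Gorenstein, and let $a$ and $\epsilon$ be as in Corollary~\ref{cor:param}. Let $\cD\subseteq\Db(A)$ consist of the objects with cohomology in nonnegative internal degrees. Let $\cP\subseteq\cD$ be the thick subcategory generated by the $A(-i)$ with $i\ge0$. For $n\ge0$, let $\cS_{\ge n}\subseteq\cD$ be the thick subcategory generated by the $\kk(-j)$ with $j\ge n$.

The inclusion $\cD\subseteq\Db(A)$ has the right adjoint $M\mapsto M_{\ge0}$, whose kernel is generated by the $\kk(j)$ with $j>0$. It also has a left adjoint, which divides the minimal resolution by the submodule generated in negative internal degrees. The kernel of the left adjoint is generated by the $A(i)$ with $i>0$. It follows that
$$
\cD/\cS_{\ge0}\simeq\Dqgr(A)\qquad\text{and}\qquad\cD/\cP\simeq\Dsg(A).
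$$
The first half of the next lemma is the part of Orlov's argument that does not use (G3); cf.\ \cite[Lemma 4.2]{BS}. The second half is our substitute for (G3).

\begin{lemma}\label{lem:triangular}
The inclusion $\cP\subseteq\cD$ has a left adjoint $L$. Hence there is a weak semiorthogonal decomposition $\cD=\langle\cP,\cT\rangle$ with $\cT\simeq\Dsg(A)$. For $j\ge0$, write
$$
[L\kk(-j)]=\sum_{i\ge0}c_{ij}[A(-i)]\quad\text{in }K_0(\cP).
$$
Then $c_{ij}=0$ if $i>j+a$, and $c_{ij}=\epsilon$ if $i=j+a$.
\end{lemma}

\begin{proof}
Let $M\in\cD$. Let $P$ be the minimal resolution of $DM$, and let $P'\subseteq P$ be the submodule spanned by the finitely many generators of internal degree at most $0$. By (G2), we have an exact triangle
$$
D(P/P')\to M\to DP',
$$
and $DP'\in\cP$. For $i\ge0$, duality gives $\RHom_A(D(P/P'),A(-i))_0\simeq(P/P')_{-i}=0$. So $LM=DP'$ defines the left adjoint.

For $M=\kk(-j)$, a generator of $P$ of internal degree $-i$ contributes a shift of $A(-i)$ to $DP'$. Hence $c_{ij}$ is the coefficient of $t^{-i}$ in $\beta_{DM}$. By Lemma~\ref{lem:euler} and Corollary~\ref{cor:param}(2), we have $\beta_{DM}=\epsilon t^{-j-a}/h_A(t)$. Since $1/h_A\in1+t\Z[[t]]$, the claim follows.
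\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:invariants}]
Recall that $E$ sends semiorthogonal decompositions to direct sums, and that the map $E(\kk)\to E(\mathcal C)$ induced by an object of $\mathcal C$ depends additively on its class in $K_0(\mathcal C)$. The categories $\cP$ and $\cS_{\ge n}$ are generated by infinite exceptional collections. As $E$ preserves filtered colimits, we obtain
$$
E(\cP)\simeq\bigoplus_{i\ge0}E(\kk),\qquad E(\cS_{\ge n})\simeq\bigoplus_{j\ge n}E(\kk),\qquad E(\cD)\simeq E(\cP)\oplus E(\cT).
$$
The projection $E(\cD)\to E(\cP)$ is induced by $L$. Its restriction to $E(\cS_{\ge n})$ is thus given by the integer matrix $(c_{ij})$ of Lemma~\ref{lem:triangular}.

Suppose $a\ge0$. By Lemma~\ref{lem:triangular}, the classes $[A(-i)]$ for $0\le i<a$, together with the classes $[L\kk(-j)]$ for $j\ge0$, form a basis of $K_0(\cP)$. Therefore the map
$$
E(\cS_{\ge0})\oplus E(\kk)^{\oplus a}\oplus E(\cT)\to E(\cD)
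$$
induced by the two inclusions and the objects $A(-a+1),\dots,A$ is an equivalence. The cofiber of $E(\cS_{\ge0})\to E(\cD)$ is $E(\Dqgr(A))$. So $E(\kk)^{\oplus a}\oplus E(\cT)\to E(\Dqgr(A))$ is an equivalence, which proves (1).

Now suppose $a\le0$, and set $b=-a$. The classes $[L\kk(-j)]$ for $j\ge b$ form a basis of $K_0(\cP)$, and so $E(\cS_{\ge b})\oplus E(\cT)\to E(\cD)$ is an equivalence. Consider the map
$$
\theta\colon E(\cD)\to E(\Dqgr(A))\oplus E(\kk)^{\oplus b}
$$
induced by the quotient functor and the functors $M\mapsto M_i$ for $0\le i<b$. The first component has fiber $E(\cS_{\ge0})$. On this fiber, the second component is the projection onto the summands with $j<b$. Hence the fiber of $\theta$ is $E(\cS_{\ge b})$, and $\theta$ restricts to an equivalence on $E(\cT)$. This proves (2).
\end{proof}

Finally, let $\kk=\mathbb C$. Blanc \cite{Bla} constructs a localizing invariant $K^{\mathrm{top}}$ and a natural Chern character $K^{\mathrm{top}}_*(\mathcal C)\otimes_\Z\mathbb C\to\mathrm{HP}_*(\mathcal C)$. As in \cite[Section 5]{BS}, we say that the \emph{Lattice Conjecture} holds for a dg-category $\mathcal C$ if this map is an isomorphism.

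\begin{cor}\label{cor:lattice}
Let $A$ be an Iwanaga-Gorenstein dg-algebra over $\mathbb C$. The Lattice Conjecture holds for $\Dsg(A)$ if and only if it holds for $\Dqgr(A)$.
\end{cor}

\begin{proof}
The dg-functors in Theorem~\ref{thm:invariants} induce the stated equivalences on $K^{\mathrm{top}}$ and on $\HH$. The latter equivalence is compatible with the circle action, so they also induce an equivalence on $\mathrm{HP}$. The result follows from the naturality of the Chern character, together with the fact that the conjecture holds for the dg-category $\mathbb C$.
\end{proof}

\end{document}
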